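\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{Rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\An}{\mathrm{An}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Map}{\mathrm{Map}}
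\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\aut}{\mathrm{aut}}
\newcommand{\Baut}{\mathrm{Baut}}
\newcommand{\BHomeo}{\mathrm{BHomeo}}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\title{Dimension and tangent spheres of homology manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a connected locally compact ANR whose total local homology is infinite cyclic at every point is finite dimensional and cohomologically smooth. This removes all hypercompleteness assumptions from the main theorem of Land and Volpe on homology manifolds. More generally, a locally metrizable locally compact Hausdorff space is cohomologically smooth over $\Z$ as soon as the stalks of its dualizing sheaf are invertible. We then show that the unstable dualizing sheaf of a $d$-dimensional ANR homology manifold is the fibrewise suspension of a canonical $S^{d-1}$-fibration, also in families. This answers a question of Land and Volpe. Finally, we construct first countable compact homotopy manifolds which are not cohomologically smooth, so that local metrizability cannot be dropped.
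\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Motivation}
The classical definition of a $d$-dimensional homology manifold has two ingredients. The first is pointwise: the local homology groups are those of $\R^d$. The second is that the space has finite dimension. Finite dimensionality is assumed in the foundational results of the subject. These include Bredon's proof of Wilder's local orientability conjecture \cite{Bre69}, the theorem of Harlap and Mitchell that second countable homology manifolds are cohomologically locally connected \cite{Har,Mit}, and Scholze's proof that ENR homology manifolds are cohomologically smooth \cite[Proposition 7.9]{Sch}.

Land and Volpe \cite{LV} recently replaced finite dimensionality by hypercompleteness. Their main theorem concerns a locally compact ANR $X$ with the local homology of $\R^d$. If $X$ is $\F_p$-hypercomplete for every prime $p$, they show that it is cohomologically smooth for sheaves of spectra and, when compact, a Poincar\'e duality complex. If $X$ is hypercomplete, they refine its dualizing sheaf $\omega_X$ to a pointed $S^d$-fibration $\omega_X^{\An_*}$, functorially in homeomorphisms. They ask whether $\omega_X^{\An_*}$ is the suspension of a canonical $S^{d-1}$-fibration, and they expect a negative answer.

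We show that none of these hypotheses is needed, and that the answer to the question is positive. For a map $\xi$ from the homotopy type of $X$ to an anima $B$, write $\aut^\xi(X)$ for the automorphism group of $\xi$ in $\An_{/B}$.

\begin{introthm}\label{thm:A}
Let $X$ be a connected locally compact ANR such that $\bigoplus_k H_k(X,X\setminus\{x\};\Z)$ is infinite cyclic for every $x\in X$. Then the degree $d$ of its generator does not depend on $x$, and the following hold.
\begin{enumerate}
\item $X$ has covering dimension $d$. In particular, it is an ENR and it is hypercomplete.
\item $X$ is cohomologically smooth for sheaves of spectra. If $X$ is compact, it is a $d$-dimensional Poincar\'e duality complex with Spivak tangent fibration $T_X\simeq\omega_X$.
\item There is a canonical map $\xi_X\colon X\to\Baut(S^{d-1})$ whose fibrewise unreduced suspension is $\omega_X^{\An_*}$. If $X$ is a topological manifold, $\xi_X$ is the sphere fibration of its tangent bundle.
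\item The map $\BHomeo(X)\to\Baut^{\omega_X^{\An_*}}(X)$ of \cite{LV} lifts to $\Baut^{\xi_X}(X)$. For compact $X$ we obtain a commutative square
\[\begin{tikzcd}
\BHomeo(X)\ar[r]\ar[d] & \Baut^{\xi_X}(X)\ar[d]\\
\Baut(X)\ar[r] & \Baut^{T_X}(X).
\end{tikzcd}\]
\end{enumerate}
\end{introthm}

\begin{Rmk}
\begin{enumerate}
\item Poincar\'e duality in (2), and the version of the square in (4) with $\omega_X^{\An_*}$ in place of $\xi_X$, follow from \cite{LV} once smoothness and hypercompleteness are known. Our contribution is to establish these two properties and to construct $\xi_X$.
\item For a single $X$ of large dimension, obstruction theory produces some desuspension of $\omega_X^{\An_*}$. The point of (3) and (4) is that the construction involves no choices and applies to fibre bundles over bases of arbitrary dimension. In this generality no further desuspension exists, see Remark~\ref{rmk:optimal}.
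\item We do not address whether $T_X$ comes from a stable euclidean bundle. For that question, see \cite{HLWW}.
\end{enumerate}
\end{Rmk}

\subsection*{More details}
Theorem~\ref{thm:A} is deduced from more general results on locally compact Hausdorff (LCH) spaces. Let $R$ be a connective $\bE_\infty$-ring and let $a\colon X\to *$ be the projection. Following \cite{LV}, we call $X$ \emph{$R$-locally contractible} if the constant sheaf functor $a^*$ on $R$-modules has a left adjoint. It is \emph{$R$-smooth} if, in addition, $\omega_X^R=a^!R$ is invertible.

\subsection*{A pointwise criterion for smoothness}
Suppose that all stalks of $\omega_X^R$ are invertible. For every residue field $K=\pi_0(R)/\mathfrak m$, with $\mathfrak m$ maximal, we then have $(\omega_X^R)_x\otimes_RK\simeq K[d_K(x)]$ for an integer $d_K(x)$. We say that the stalks have \emph{locally constant degree} if every $d_K\colon X\to\Z$ is locally constant.

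\begin{introthm}[Theorem~\ref{thm:smooth}]\label{thm:B}
Let $X$ be a locally metrizable LCH space. Assume that $R$ is a field or a countable principal ideal domain, or that $X$ is $R$-locally contractible. Then $X$ is $R$-smooth if and only if the stalks of $\omega_X^R$ are invertible and have locally constant degree. The condition on the degree can be omitted if $\Spec\pi_0(R)$ is connected and $2$ is not a unit in $\pi_0(R)$.
\end{introthm}

For $R=\Z$, smoothness of a locally metrizable LCH space is thus equivalent to invertibility of the stalks of $\omega_X^\Z$, with no assumption on dimension or local connectivity. The closest earlier result is \cite[Theorem 4.15]{LV}. It does not need metrizability, but it assumes local contractibility, hypercompleteness over all residue fields, and that the stalks are abstractly equivalent along each component.

Our starting point is that a closed set along which one section generates the stalks of $\omega_X^R$ is automatically of finite cohomological dimension. We apply this to a piece of the non-smooth locus, found by a Baire category argument. Baire's theorem was used in a related way by Bredon and Bryant for homogeneous ENRs \cite{Bre70,Bry}. The passage from countability to local connectivity follows an idea of Harlap and Mitchell, and the use of the equivalence $\sHom(\omega_X^R,\omega_X^R)\simeq R_X$ comes from \cite{Sch,LV}.

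\subsection*{The tangent sphere fibration}
An \emph{$\An_*$-homotopy manifold} of dimension $d$ is an LCH space $X$ which is locally of constant shape and for which the cofibre of $\sh(X\setminus\{x\})\to\sh(X)$ is $S^d$ for every $x$ \cite{LV}. The locally metrizable ones turn out to be hypercomplete (Corollary~\ref{cor:hyper}).

\begin{introthm}[Theorem~\ref{thm:xi}]\label{thm:C}
Let $X$ be a hypercomplete $\An_*$-homotopy manifold of dimension $d\geq1$, and let $f\colon E\to B$ be a fibre bundle with fibre $X$ over a CW complex. Then the relative unstable dualizing sheaf $\omega_f^{\An_*}$ is the fibrewise suspension of a canonical $S^{d-1}$-fibration $\xi_f$, whose formation commutes with base change.
\end{introthm}

As in the work of Fadell \cite{Fad}, we use the complement of the diagonal. Punctured neighbourhoods in $X$ need not resemble spheres up to homotopy, as the cone on a homology sphere shows. Maps from them \emph{into} $S^{d-1}$, however, do not detect the difference. We prove that the germs of degree $\pm1$ maps $(U\times U)\setminus\Delta\to S^{d-1}$ form a torsor under $\aut(S^{d-1})$, and this torsor defines $\xi_X$.

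\subsection*{The role of metrizability}
One may hope to remove hypercompleteness from the results of \cite{LV} for all LCH spaces. This is impossible, even for first countable spaces.

\begin{introthm}[Theorem~\ref{thm:example}]\label{thm:D}
For every $d\geq3$ there is a first countable compact $\An_*$-homotopy manifold of dimension $d$ with contractible shape. It is not $R$-smooth for any non-zero connective $\bE_\infty$-ring $R$.
\end{introthm}

\section{Recollections on sheaves and smoothness}

We fix notation and state the results of \cite{LV} that we use. For the six operations on LCH spaces we refer to \cite{Vol}. Throughout, $R$ is a non-zero connective $\bE_\infty$-ring, ANRs are separable and metrizable, and fields count as principal ideal domains (PIDs). We write $M[n]=\Sigma^nM$, $M^\vee=\hom_R(M,R)$ and $M_X=a^*M$. Cohomology of topological spaces means sheaf cohomology.

\subsection{Stable coefficients}
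A sheaf is \emph{hypercomplete} if it is local for the maps which are equivalences on all stalks. Truncated sheaves are hypercomplete. A space is hypercomplete, respectively $R$-hypercomplete, if all sheaves of anima, respectively of $R$-modules, on it are hypercomplete.

Let $X$ be an LCH space. With $U$ ranging over open and $A$ over compact subsets, we have
\begin{equation}\label{eq:formulas}
\omega_X^R(U)=\Gamma_c(U;R)^\vee,\qquad
\Gamma(A;F|_A)=\colim_{U\supseteq A}F(U),\qquad
\Gamma_c(U;\omega_X^R)=\colim_{A\subseteq U}\Gamma(A;R)^\vee.
\end{equation}
The last formula holds because $\Gamma(A;R)^\vee$ is the module of sections of $\omega_X^R$ supported in $A$.

The definition of $R$-smoothness in the introduction agrees with Scholze's cohomological smoothness \cite[Remark 2.19, Corollary 2.28]{LV}. A sheaf is invertible exactly when it is locally constant with invertible stalks \cite[Lemma 4.13]{LV}. Local contractibility amounts to $a^*$ preserving limits, so both it and smoothness are local properties.

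\begin{proposition}[{\cite[2.17, 2.22, 2.28, 3.8, 4.6 and Appendix A]{LV}}]\label{prop:recall}
Let $X$ be an $R$-locally contractible LCH space, and let $a_\sharp$ be the left adjoint of $a^*$.
\begin{enumerate}
\item We have $a_\sharp\simeq a_!(-\otimes\omega_X^R)$ and $a^!\simeq\omega_X^R\otimes a^*$, and the unit $R_X\to\sHom(\omega_X^R,\omega_X^R)$ is an equivalence.
\item Constant sheaves of $R$-modules on $X$ are hypercomplete, and $X$ is locally connected.
\item The stalk $(\omega_X^R)_x$ is the cofibre of $a_\sharp R_{X\setminus\{x\}}\to a_\sharp R_X$.
\end{enumerate}
\end{proposition}

If $R\to R'$ is a ring map, such an $X$ is also $R'$-locally contractible, and $\omega_X^{R'}\simeq\omega_X^R\otimes_RR'$ by (1).

For a PID $R$, we write $\dim_R^!X\leq n$ if $H_c^k(U;R)=0$ for all open $U\subseteq X$ and all $k>n$. The same vanishing then holds for the cohomology of compact subsets, and $X$ is $R$-hypercomplete \cite[Proposition 3.30, Lemma 3.32]{LV}. A non-empty $R$-smooth space whose dualizing sheaf has stalks $R[n]$ has $\dim_R^!=n$ \cite[Lemma 3.33]{LV}. For $Y\subseteq X$ closed, the localization sequence gives
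\begin{equation}\label{eq:dim}
\dim_R^!X\leq\max\{\dim_R^!Y,\ \dim_R^!(X\setminus Y)\}.
\end{equation}
We also use that the compactly supported cohomology of a second countable LCH space, with coefficients in a rank one local system over $R$, is countably generated. For constant coefficients, write the one-point compactification as a sequential limit of finite polyhedra. The general case follows by Mayer--Vietoris and passage to a countable union.

\subsection{Unstable coefficients}\label{subsec:unstable}
A space is \emph{$\An$-locally contractible}, or locally of constant shape, if $a^*\colon\An\to\Shv(X;\An)$ has a left adjoint. It is then $R$-locally contractible for every $R$, its locally constant sheaves are hypercomplete, and they correspond to functors on $\sh(X)$, see \cite[Appendix A.1]{HA}. Locally compact ANRs are $\An$-locally contractible, and the shapes of their open subsets are the weak homotopy types \cite[Corollary 3.28]{LV}.

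Let $X$ be an $\An$-locally contractible LCH space, and let $f\colon E\to B$ be a fibre bundle with fibre $X$ over a CW complex. Then $E$ and $E\times_BE$ are $\An$-locally contractible. Pullback along the first projection $p\colon E\times_BE\to E$ has a left adjoint $p_\sharp$, compatible with base change. The unstable dualizing sheaf is $\omega_f^{\An_*}=p_\sharp\Delta_*S^0$, formed in pointed sheaves. For $B=*$ it is denoted $\omega_X^{\An_*}$, and its suspension spectrum is $\omega_X=\omega_X^\bS$. See \cite[4.1--4.4 and the proof of Theorem 4.29]{LV}.

\begin{proposition}[{\cite[4.26, 4.27, 4.29]{LV}}]\label{prop:recallunstable}
Let $X$ and $f$ be as above.
\begin{enumerate}
\item If all stalks of $\omega_X$ are $\bS[d]$ with $d\geq2$, then $X$ is an $\An_*$-homotopy manifold.
\item If $X$ is a hypercomplete $\An_*$-homotopy manifold of dimension $d$, then $\omega_f^{\An_*}$ is locally constant with stalks $S^d$. In particular, $X$ is $\bS$-smooth and $\Z$-smooth.
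\end{enumerate}
\end{proposition}

\section{Homology manifolds}

In this section we prove Theorem~\ref{thm:B}, first over a field and then in general. Afterwards we pass from cohomological dimension to covering dimension. Two algebraic lemmas on towers are proved in Appendix~\ref{app}.

\subsection{Cohomological dimension and local contractibility}
The next lemma is the source of all our dimension bounds. The splitting at the start of its proof also appears in the proof of \cite[Theorem 4.15]{LV}. We combine it with the fact that the sections of a dualizing sheaf are uniformly bounded below.

\begin{lemma}\label{lem:key}
Let $R$ be a PID, $X$ an LCH space and $Y\subseteq X$ a closed subset. Suppose that $s\colon R_X[e]\to\omega_X^R$ is an equivalence on the stalk at every point of $Y$. Then $\dim_R^!Y\leq e+2$, and $s|_Y\colon R_Y[e]\to\omega_X^R|_Y$ is an equivalence.
\end{lemma}
\begin{proof}
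The sheaf $R_Y[e]$ is truncated, hence hypercomplete. Its identity therefore extends along $s|_Y$, so $R_Y[e]$ is a retract of $\omega_X^R|_Y$. For a compact subset $A\subseteq Y$, it follows from \eqref{eq:formulas} that $\Gamma(A;R)[e]$ is a retract of
\[\colim_{U\supseteq A}\Gamma_c(U;R)^\vee,\]
where $U$ runs through the open neighbourhoods of $A$ in $X$. Each $\Gamma_c(U;R)$ has homotopy groups in degrees $\leq0$, and $R$ has global dimension at most one. So this colimit has homotopy groups in degrees $\geq-1$. We conclude that $H^k(A;R)=0$ for $k>e+1$.

For a relatively compact open subset $O$ of $Y$, the exact sequence
\[H^{k-1}(\overline O\setminus O;R)\to H_c^k(O;R)\to H^k(\overline O;R)\]
gives $H_c^k(O;R)=0$ for $k>e+2$. Every open subset of $Y$ is a filtered union of such sets, so $\dim_R^!Y\leq e+2$. Hence $Y$ is $R$-hypercomplete, and $s|_Y$ is an equivalence.
\end{proof}

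We will obtain local contractibility from the following variant of \cite[Lemma 4.11]{LV}.

\begin{lemma}\label{lem:clc}
Let $R$ be a PID and $X$ an LCH space with $\dim_R^!X<\infty$. Suppose that for all $k$, all $x\in X$ and all open $V\ni x$, there is an open $V'$ with $x\in V'\subseteq V$ such that $H^k(V;R)\to H^k(V';R)$ has finitely generated image. Then $X$ is $R$-locally contractible.
\end{lemma}
\begin{proof}
Fix $x$. For compact neighbourhoods $A$ of $x$, restriction to $x$ gives a natural splitting $\Gamma(A;R)\simeq R\oplus\widetilde\Gamma(A)$, and $\colim_A\widetilde\Gamma(A)=0$. By the hypothesis, for given $A$ and $k$ the map $\pi_k\widetilde\Gamma(A)\to\pi_k\widetilde\Gamma(A')$ is zero once $A'$ is small enough. Since the dimension is finite, one $A'$ works for all $k$. Over a PID, a composite of two maps which vanish on homotopy groups is null. So $\widetilde\Gamma(A)\to\widetilde\Gamma(A'')$ is null for some smaller neighbourhood $A''$.

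As $A$ is compact, $\Gamma(A;M)\simeq\Gamma(A;R)\otimes_RM$ for every $M\in\Mod_R$. Open and compact neighbourhoods of $x$ are mutually cofinal. For any family of modules $M_i$, the stalk of $\prod_ia^*M_i$ at $x$ is therefore
\[\colim_A\prod_i\bigl(M_i\oplus(\widetilde\Gamma(A)\otimes_RM_i)\bigr)\simeq\prod_iM_i.\]
Thus $a^*\prod_iM_i\to\prod_ia^*M_i$ is an equivalence on stalks. It is an equivalence because $X$ is $R$-hypercomplete. Hence $a^*$ preserves limits and has a left adjoint.
\end{proof}

\subsection{Smoothness over a field}

\begin{proposition}\label{prop:field}
Let $K$ be a field and $X$ a second countable LCH space with $(\omega_X^K)_x\simeq K[d(x)]$ for all $x$. Assume that $d$ is constant or that $K=\F_2$. Then $X$ is $K$-smooth.
\end{proposition}
\begin{proof}
Write $\omega=\omega_X^K$. Let $W$ be the largest $K$-smooth open subset of $X$, and suppose that $Y=X\setminus W$ is non-empty. We are free to replace $X$ by any open subset which meets $Y$. The set $W$ is the disjoint union of the open sets $W_n=\{x\in W\mid d(x)=n\}$, and $\omega|_{W_n}$ is a rank one local system placed in degree $n$. If $K=\F_2$, this local system is trivial.

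\smallskip\noindent\emph{Step 1: we may assume that there is a map $s\colon K_X[e]\to\omega$ such that $s|_Y$ is an equivalence, and that $\dim_K^!Y\leq e+2$.}

Fix a countable basis of $X$. For each $k$ and each pair $V'\subseteq V$ of basic open sets for which $\pi_k\omega(V)\to\pi_k\omega(V')$ has finite rank, choose a basis of the image. This gives countably many classes $s_\alpha\in\pi_{e_\alpha}\omega(U_\alpha)$.

At every point $x$, some $s_\alpha$ has non-zero germ. Indeed, choose a neighbourhood basis $V_0\supseteq V_1\supseteq\cdots$ of basic open sets such that a generator of $\omega_x$ is defined on $V_0$. Lemma~\ref{lem:towerfield}, applied to the tower $H_c^{d(x)}(V_n;K)$, shows that $\pi_{d(x)}\omega(V_0)\to\pi_{d(x)}\omega(V_n)$ has finite rank for some $n$. One of the chosen basis elements of its image is non-zero at $x$.

The sets $\{y\in Y\cap U_\alpha\mid(s_\alpha)_y\neq0\}$ thus form a countable cover of $Y$ by locally closed subsets. By Baire's theorem one of them is somewhere dense in $Y$. Being locally closed, it contains a non-empty open subset of $Y$. After shrinking $X$, the corresponding class $s$ is defined on $X$ and is non-zero at every point of $Y$. It then generates these stalks, and Lemma~\ref{lem:key} applies.

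\smallskip\noindent\emph{Step 2: for $A\subseteq V\subseteq X$ with $A$ compact and $V$ open, the map $H^k(V;K)\to H^k(A;K)$ has finite rank.}

By Step 1 there is a fibre sequence
\[\Gamma_c(V\cap W;\omega)\to\Gamma_c(V;\omega)\to\Gamma_c(V\cap Y;K)[e].\]
The homotopy groups of the outer terms have countable dimension, and so do those of the middle term. Choose a cofinal sequence $A=A_0\subseteq A_1\subseteq\cdots$ of compact subsets of $V$. By \eqref{eq:formulas}, we have $\pi_k\Gamma_c(V;\omega)=\colim_nH^k(A_n;K)^\vee$. Lemma~\ref{lem:towerfield} shows that $H^k(A_n;K)\to H^k(A;K)$ has finite rank for some $n$, which proves the claim.

\smallskip\noindent\emph{Step 3: we may assume that $X$ is $K$-locally contractible and connected.}

We first arrange that $d$ is bounded above on $W$. Only the case $K=\F_2$ needs an argument. Let $n>e+3$. In the exact sequence
\[\pi_n\omega(X)\to\pi_n\omega(W)\to H_c^{n-1}(Y;K)^\vee\]
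the last term vanishes. Consider the class in $\pi_n\omega(W)$ which trivializes $\omega$ on $W_n$ and is zero on $W\setminus W_n$. It extends to a class on $X$, whose germs along $Y$ vanish because $n\neq e$. The support of this class is thus $W_n$, so $W_n$ is closed as well as open in $X$.

Let $A$ be a compact neighbourhood of a point of $Y$. The characteristic functions of those $W_n$ with $n>e+3$ which meet $A$ are linearly independent in the image of $H^0(X;K)\to H^0(A;K)$. By Step 2 there are only finitely many of them. Replacing $X$ by the interior of $A$ makes $d$ bounded above on $W$.

Now $\dim_K^!X<\infty$ by \eqref{eq:dim}. By Step 2 and Lemma~\ref{lem:clc}, $X$ is $K$-locally contractible. In particular it is locally connected, and we replace it by a component which meets $Y$.

\smallskip\noindent\emph{Step 4: the map $s$ is an equivalence.}

Let $C=\cofib(s)$, let $j\colon W\to X$ be the inclusion, and let $\bD=\sHom(-,\omega)$. Under the equivalence $K_X\simeq\bD\omega$ of Proposition~\ref{prop:recall}, the map $\bD(s)$ becomes $s[-e]$. Hence $\bD C\simeq C[-e-1]$. By Step 1 we have $C\simeq j_!j^*C$, so $\bD C$ lies in the essential image of $j_*$. Therefore $C\simeq j_*j^*C$, and
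\begin{equation}\label{eq:link}
\colim_{V\ni y}\Gamma(V\cap W;C)\simeq C_y=0\qquad\text{for all }y\in Y.
\end{equation}

Let $W'$ be a component of $W$, contained in $W_n$. It is open in $X$ and closed in $W$. As $X$ is connected and $Y$ is non-empty, the closure of $W'$ contains a point $y\in Y$. Put
\[N=\colim_{V\ni y}\Gamma(V\cap W';K).\]
This module has homotopy groups in degrees $\leq0$, and the constant function $1$ shows that $\pi_0N\neq0$. Passing to a direct summand in \eqref{eq:link}, we see that $s$ induces an equivalence
\[N[e]\xrightarrow{\ \simeq\ }\colim_{V\ni y}\Gamma(V\cap W';\omega).\]
If $K=\F_2$, the target is $N[n]$, which forces $n=e$. If $d$ is constant, then $n=e$ by assumption. In both cases $s|_{W'}$ is a section of a rank one local system on a connected space. It is not zero because $N\neq0$, so it is a trivialization.

Thus $j^*C=0$, and hence $C=0$. So $X$ is $K$-smooth, contradicting $Y\neq\emptyset$.
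\end{proof}

\begin{corollary}\label{cor:char2}
Let $K$ be a field of characteristic $2$ and $X$ a second countable LCH space with $(\omega_X^K)_x\simeq K[d(x)]$ for all $x$. Then $d$ is locally constant.
\end{corollary}
\begin{proof}
Let $V_0\supseteq V_1\supseteq\cdots$ be a basis of open neighbourhoods of $x$. Apply Lemma~\ref{lem:towerfield} to the tower $H_c^k(V_n;K)=H_c^k(V_n;\F_2)\otimes K$. Ranks do not change under field extension, so the tower $H_c^k(V_n;\F_2)$ is pro-isomorphic to a tower of finite dimensional vector spaces. For such spaces, duality commutes with extension of scalars. Hence $\pi_k(\omega_X^K)_x\cong\pi_k(\omega_X^{\F_2})_x\otimes K$ for all $k$, and $(\omega_X^{\F_2})_x\simeq\F_2[d(x)]$. By Proposition~\ref{prop:field}, $\omega_X^{\F_2}$ is locally constant.
\end{proof}

\subsection{General coefficients}

\begin{theorem}\label{thm:smooth}
Let $X$ be a locally metrizable LCH space. Assume that
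\begin{enumerate}
\item[(a)] $R$ is a field or a countable PID, or that
\item[(b)] $X$ is $R$-locally contractible.
\end{enumerate}
Then $X$ is $R$-smooth if and only if the stalks of $\omega_X^R$ are invertible and have locally constant degree. If $\Spec\pi_0(R)$ is connected and $2$ is not a unit in $\pi_0(R)$, the condition on the degree can be omitted.
\end{theorem}
\begin{proof}
The conditions are necessary since invertible sheaves are locally constant. For the converse we may work locally, and so assume that $X$ is second countable.

For every residue field $K$ we have $\omega_X^K\simeq\omega_X^R\otimes_RK$. In case (a) this holds because $K$ is a perfect $R$-module, and in case (b) by Proposition~\ref{prop:recall}. Thus $(\omega_X^K)_x\simeq K[d_K(x)]$. If $\Spec\pi_0(R)$ is connected, then $d_K(x)$ does not depend on $K$. If moreover $2$ is not a unit, some $K$ has characteristic $2$, and Corollary~\ref{cor:char2} shows that the degree is locally constant. In all cases, Proposition~\ref{prop:field} now implies that $X$ is $K$-smooth for every $K$. In particular $X$ is locally connected, and we are done if $R$ is a field.

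Fix $x\in X$ and let $L=(\omega_X^R)_x$. Since $L$ is compact, its identity extends to a map $s\colon L_U\to\omega_U^R$ on a connected open neighbourhood $U$ of $x$. For each $K$, the map $s\otimes_RK$ is, up to a shift, a section of a rank one local system. It is non-zero at $x$, and hence everywhere. For $y\in U$, the cofibre of $s_y$ is therefore a perfect $R$-module which vanishes over every residue field. By Nakayama's lemma it has no lowest non-zero homotopy group, so it is zero. Thus $s$ is an equivalence on all stalks.

In case (b) we finish as in \cite[Theorem 4.15]{LV}. The sheaf $L_U$ is hypercomplete, so $s$ has a retraction $r$. By Proposition~\ref{prop:recall}, $sr$ is multiplication by a class $u\in\pi_0\Gamma(U;R)$. It induces the identity on every stalk, and the stalks are invertible, so every germ of $u$ is $1$. Hence $sr$ is locally homotopic to the identity, and $s$ is an equivalence.

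Finally, let $R$ be a countable PID, so that $L\simeq R[d]$ for some $d$. By Lemma~\ref{lem:key}, $\dim_R^!U<\infty$ and $s$ is an equivalence. It remains to prove that $U$ is $R$-locally contractible. Let $V_0\supseteq V_1\supseteq\cdots$ be any basis of open neighbourhoods of a point in $U$. The map $s$ gives compatible isomorphisms
\[H^k(V_n;R)\cong\pi_{d-k}\bigl(\Gamma_c(V_n;R)^\vee\bigr).\]
The colimit of these groups is $R$ or $0$, and so is countable. By Lemma~\ref{lem:towerPID}, the map $H^k(V_0;R)\to H^k(V_n;R)$ has finitely generated image for some $n$. Lemma~\ref{lem:clc} completes the proof.
\end{proof}

\begin{remark}
The prime $2$ is essential in the last assertion. If $2$ is a unit in $\pi_0(R)$, the dualizing sheaf of the open cone on $S^1\times\R P^2$ has stalk $R[2]$ at the cone point and stalk $R[4]$ elsewhere.
\end{remark}

\subsection{Covering dimension}
Integral cohomological dimension and covering dimension agree for compact ANRs, by an argument due to Walsh, see \cite[\S12]{Dra}. The same idea works for spaces which are locally of constant shape.

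\begin{proposition}\label{prop:covering}
Let $X$ be a non-empty $\An$-locally contractible LCH space which is $\Z$-smooth, with $\omega_X^\Z$ in degree $d$. Then every compact subset of $X$ has covering dimension at most $d+1$, and $X$ is hypercomplete. If $X$ is second countable, its covering dimension is $d$.
\end{proposition}
\begin{proof}
Let $A\subseteq C$ be compact subsets and let $g\colon A\to S^{d+1}$ be continuous. To prove $\dim C\leq d+1$ we must extend $g$ over $C$. For a compact Hausdorff space $Z$ there is a natural bijection $[Z,S^{d+1}]\cong\pi_0\Gamma(Z;S^{d+1})$ \cite[7.1.0.1]{HTT}. By \eqref{eq:formulas}, the class of $g$ is the restriction of a section over an open set $U\supseteq A$, that is, of a map $\sh(U)\to S^{d+1}$.

By Proposition~\ref{prop:recall} and the localization sequence,
\[H_k(\sh(X),\sh(U);\Z)\cong\pi_k\Gamma_c(X\setminus U;\omega_X^\Z|_{X\setminus U}),\]
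and this vanishes for $k>d$. So $H^k(\sh(X),\sh(U);M)=0$ for $k>d+1$ and every abelian group $M$. The obstructions to extending our map over $\sh(X)$ lie in $H^{k+1}(\sh(X),\sh(U);\pi_kS^{d+1})$ for $k\geq d+1$, so an extension exists. Restricting the resulting section to $C$ shows that $g$ extends over $C$ up to homotopy. By Borsuk's homotopy extension theorem, $g$ itself extends.

Compact Hausdorff spaces of finite covering dimension are hypercomplete \cite[7.2.1.12, 7.2.3.6]{HTT}. Hypercompleteness is local, so $X$ is hypercomplete. If $X$ is second countable, its compact subsets are metrizable. By Alexandroff's theorem (see \cite{Dra}), their covering dimension, being finite, equals their integral cohomological dimension. The countable sum theorem then gives $\dim X=\dim_\Z^!X=d$.
\end{proof}

Together with Theorem~\ref{thm:smooth}, this yields the following.

\begin{corollary}\label{cor:hyper}
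Every locally metrizable $\An_*$-homotopy manifold is hypercomplete.\qed
\end{corollary}

\section{Homotopy manifolds}

We now construct the tangent sphere fibration and complete the proof of Theorem~\ref{thm:A}. The last subsection contains the non-metrizable example.

\subsection{Gauss maps}
Fix a hypercomplete $\An_*$-homotopy manifold $X$ of dimension $d\geq1$ and a fibre bundle $f\colon E\to B$ with fibre $X$ over a CW complex. Write $\omega=\omega_f^{\An_*}$ and $G=\aut(S^{d-1})$. For an open subset $U\subseteq E$ put
\[D(U)=U\times_BU,\qquad C(U)=D(U)\setminus\Delta(U).\]
We identify open subsets with the sheaves they represent.

\begin{construction}\label{con:sigma}
The pointed sheaf $\Delta_*S^0$ is the cofibre of $C(E)\to D(E)$, so $\omega$ is the cofibre of $p_\sharp C(E)\to p_\sharp D(E)$. The space $U\times_BE$ is covered by $D(U)$ and the complement of the diagonal, and these open sets intersect in $C(U)$. Base change and excision therefore give a pushout square
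\begin{equation}\label{eq:pushout}
\begin{tikzcd}
p_\sharp C(U)\ar[r]\ar[d] & p_\sharp D(U)\ar[d]\\
U\ar[r] & \omega|_U
\end{tikzcd}
\end{equation}
in $\Shv(U;\An)=\Shv(E;\An)_{/U}$, naturally in $U$.

For an anima $S$, a map $\lambda\colon\sh C(U)\to S$ is the same as a map $p_\sharp C(U)\to S_U$. Together with the map from $p_\sharp D(U)$ to the terminal object $U$, it induces on pushouts a pointed map
\[\sigma(\lambda)\colon\omega|_U\to(\Sigma S)_U,\]
where $\Sigma$ denotes the unreduced suspension. This is natural in $U$ and in $S$.
\end{construction}

\begin{definition}
A \emph{Gauss map} on $U$ is a map $\lambda\colon\sh C(U)\to S^{d-1}$ such that $\sigma(\lambda)$ is an equivalence. The Gauss maps form a union of components $\cG_f(U)\subseteq\Map(\sh C(U),S^{d-1})$. This defines a presheaf $\cG_f$ on $E$, on which $G$ acts by postcomposition.
\end{definition}

To compute the stalks of $\cG_f$ we use the following piece of obstruction theory. It makes no assumption on fundamental groups.

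\begin{lemma}\label{lem:postnikov}
Let $m\geq0$ and let $(L_i)$ be a cofiltered diagram of anima. Put
\[\Phi(A)=\colim_i\Map(L_i,A),\qquad\widetilde H^*(L;M)=\colim_i\widetilde H^*(L_i;M).\]
Assume that
\begin{enumerate}
\item there is an $N$ such that $H^k(L_i;M)=0$ for all $k>N$, all $i$ and all abelian groups $M$;
\item there is an isomorphism $\widetilde H^*(L;M)\cong\widetilde H^*(S^m;M)$, natural in $M$.
\end{enumerate}
Let $\Phi^\times\subseteq\Phi(S^m)$ consist of those $\lambda$ which have degree $\pm1$, meaning that they induce an isomorphism on $\widetilde H^m(-;\Z)$. Then $\Phi^\times$ is non-empty, and for every $\lambda\in\Phi^\times$ the orbit map $\aut(S^m)\to\Phi^\times$ is an equivalence.
\end{lemma}
\begin{proof}
If $m=0$, then $\Phi(S^0)=\colim_iH^0(L_i;\F_2)$ is a set with four elements. Two are constant, and the other two are exchanged by $\aut(S^0)$. A non-constant element takes both values on every $L_i$ on which it is defined. Its degree is thus non-zero modulo every prime, and so equals $\pm1$.

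Let $m\geq1$ and $P_n=\tau_{\leq n}S^m$. Then $P_m=K(\Z,m)$, and for $n>m$ there are fibre sequences
\begin{equation}\label{eq:postnikov}
P_n\to P_{n-1}\to K(\pi_nS^m,n+1).
\end{equation}
Let $n>\max(m,N)$. By (1), the fibres of $\Map(L_i,P_n)\to\Map(L_i,P_{n-1})$ are non-empty. They are equivalent to $\Map(L_i,K(\pi_nS^m,n))$, which is $(n-N-1)$-connected. Passing to the limit of the tower, the fibres of $\Map(L_i,S^m)\to\Map(L_i,P_n)$ are $(n-N)$-connected. This bound does not depend on $i$, so
\begin{equation}\label{eq:convergence}
\Phi(S^m)\to\Phi(P_n)\quad\text{has $(n-N)$-connected fibres.}
\end{equation}

The functor $\Phi$ preserves finite limits. By (2), $\Phi(K(\pi_nS^m,n+1))$ is connected for $n>m$. A generator of $\pi_0\Phi(P_m)\cong\Z$ therefore lifts to each $\Phi(P_n)$, and by \eqref{eq:convergence} it lifts to $\Phi(S^m)$. So $\Phi^\times$ is non-empty.

Let $\lambda\in\Phi^\times$. By the naturality in (2), $\lambda$ induces an isomorphism on cohomology with arbitrary coefficients. Hence $\lambda^*\colon\Map(S^m,A)\to\Phi(A)$ is an equivalence for every $A=K(M,k)$ with $M$ abelian. By \eqref{eq:postnikov} and induction, it is an equivalence for $A=P_n$. By \eqref{eq:convergence} and the same estimate for $\Map(S^m,-)$, it is an equivalence for $A=S^m$. Restricting to the components of degree $\pm1$ gives the claim.
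\end{proof}

\begin{proposition}\label{prop:torsor}
The hypersheafification $P_f$ of $\cG_f$ is a $G$-torsor on $E$. That is, it is locally equivalent to the constant sheaf $G$ with its translation action.
\end{proposition}
\begin{proof}
Fix $z\in E$. We apply Lemma~\ref{lem:postnikov} with $m=d-1$ to the anima $\sh C(U)$, where $U$ runs through a cofinal system of open neighbourhoods of $z$. In a local trivialization of $f$ we may take $U=B'\times V$, with $B'\subseteq B$ open and contractible and $V\subseteq X$ open.

By homotopy invariance of the shape, $\sh C(U)\simeq\sh(O)$ for $O=(V\times V)\setminus\Delta(V)$. The space $X\times X$ is $\Z$-smooth, with dualizing sheaf $\omega_X^\Z\boxtimes\omega_X^\Z$ in degree $2d$. Hence $H_k(\sh(O);\Z)\cong\pi_k\Gamma_c(O;\omega_O^\Z)$ vanishes for $k>2d$. So hypothesis (1) holds with $N=2d+1$.

For hypothesis (2), map the square \eqref{eq:pushout} into constant Eilenberg--Mac Lane sheaves. This identifies $H^k(D(U),C(U);M)$ with the set of homotopy classes of pointed maps $\omega|_U\to K(M,k)_U$. Since $\omega$ is locally constant with finite stalks, the colimit of these groups over $U$ is $\widetilde H^k(\omega_z;M)$. The sets $D(U)$ form a neighbourhood basis of $(z,z)$, so $\colim_U\widetilde H^*(D(U);M)=0$. The long exact sequence of the pair now gives isomorphisms
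\begin{equation}\label{eq:cohomology}
\colim_U\widetilde H^{k-1}(C(U);M)\cong\widetilde H^k(\omega_z;M),
\end{equation}
natural in $M$. As $\omega_z\simeq S^d$, hypothesis (2) holds.

By Construction~\ref{con:sigma}, the isomorphism \eqref{eq:cohomology} and the suspension isomorphism identify $\lambda^*$ with $\sigma(\lambda)_z^*$. So a germ $\lambda$ has degree $\pm1$ if and only if $\sigma(\lambda)_z\colon\omega_z\to S^d$ is an equivalence. A map between locally constant sheaves with finite stalks is locally constant. Hence this happens if and only if $\sigma(\lambda)$ is an equivalence near $z$. The stalk of $\cG_f$ at $z$ is therefore $\Phi^\times$.

By Lemma~\ref{lem:postnikov}, every point has a neighbourhood $U$ which carries a Gauss map, and the associated orbit map $G_U\to P_f|_U$ is an equivalence on all stalks. Both sheaves are hypercomplete, so it is an equivalence.
\end{proof}

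\subsection{The tangent sphere fibration}
The torsor $P_f$ is classified by a section of the constant sheaf $BG$ on $E$, that is, by a map
\[\xi_f\colon\sh(E)\to\Baut(S^{d-1}).\]
We call $\xi_f$ the \emph{tangent sphere fibration} of $f$, and write $\xi_X$ when $B$ is a point.

\begin{theorem}\label{thm:xi}
Let $X$ be a hypercomplete $\An_*$-homotopy manifold of dimension $d\geq1$, and let $f\colon E\to B$ be a fibre bundle with fibre $X$ over a CW complex.
\begin{enumerate}
\item The fibrewise unreduced suspension of $\xi_f$ is canonically equivalent to $\omega_f^{\An_*}$.
\item Let $f'\colon E'\to B'$ be the pullback of $f$ along a map of CW complexes, and let $g\colon E'\to E$ be the projection. There is a canonical equivalence $g^*\xi_f\simeq\xi_{f'}$, compatible with (1).
\item Suppose that $N\subseteq E\times_BE$ is an open neighbourhood of the diagonal such that $p\colon N\to E$ is an $\R^d$-bundle with zero section $\Delta$. Then $\xi_f$ is the spherical fibration $N\setminus\Delta(E)\to E$.
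\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $I_f$ be the sheaf of pointed equivalences from $\omega$ to the constant sheaf $S^d$. This is the $\aut_*(S^d)$-torsor which classifies $\omega$. Construction~\ref{con:sigma} gives a map $\sigma\colon\cG_f\to I_f$. By naturality in $S$, it is equivariant along $\Sigma\colon G\to\aut_*(S^d)$. The sheaf $I_f$ is locally constant, hence hypercomplete, so $\sigma$ extends uniquely to an equivariant map $P_f\to I_f$. Such a map identifies $I_f$ with the torsor induced from $P_f$ along $\Sigma$.

(2) By base change, $g^*$ takes the square \eqref{eq:pushout} for $U$ to the square for $g^{-1}(U)$. So Gauss maps pull back to Gauss maps, and we obtain an equivariant map $\cG_f\to g_*P_{f'}$ compatible with $\sigma$. Its target is hypercomplete. It therefore induces a map of $G$-torsors $g^*P_f\to P_{f'}$, and every such map is an equivalence.

(3) The sheaf $\tau=p_\sharp(N\setminus\Delta(E))$ is the locally constant sheaf associated with the given spherical fibration, and $p_\sharp N$ is terminal. The open sets $U$ with $D(U)\subseteq N$ form a covering sieve of $E$. For these $U$ there are natural maps $p_\sharp C(U)\to\tau|_U$. By excision, they induce equivalences $\omega|_U\to\Sigma\tau|_U$. Composition with a trivialization $\tau|_U\simeq S^{d-1}_U$ thus gives a Gauss map. This defines an equivariant map from the torsor of trivializations of $\tau$ to $P_f$, which is again an equivalence.
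\end{proof}

\begin{remark}\label{rmk:optimal}
The fibre dimension $d-1$ cannot be lowered. The vertical tangent bundle of the $S^d$-bundle $f\colon\mathrm{BO}(d)\to\mathrm{BO}(d+1)$ is the universal $d$-plane bundle, so $w_d(\omega_f^{\An_*})\neq0$. On the other hand, $w_d$ vanishes for every $S^{d-2}$-fibration.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The space $X$ is $\An$-locally contractible. By Proposition~\ref{prop:recall}, the stalk $(\omega_X)_x$ is a connective spectrum with homology $H_*(X,X\setminus\{x\};\Z)$. By the Hurewicz theorem it is a shift of $\bS$. Theorem~\ref{thm:smooth} for $R=\bS$ shows that $X$ is $\bS$-smooth. In particular the degree $d$ is constant, and $X$ is $\Z$-smooth. Proposition~\ref{prop:covering} gives (1), since a finite dimensional locally compact ANR is an ENR.

By \cite[Corollary 3.36]{LV}, the shape of a compact, $\An$-locally contractible and $\bS$-smooth space is a Poincar\'e duality complex with Spivak tangent fibration $\omega_X$. This proves (2).

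If $d\geq2$, then $X$ is an $\An_*$-homotopy manifold by Proposition~\ref{prop:recallunstable}. If $d\leq1$, it is even a topological manifold, being a finite dimensional second countable homology manifold \cite[Theorem V.16.32]{Bre97}. For $d=0$ it is a point and there is nothing left to prove. For $d\geq1$, assertion (3) follows from Theorem~\ref{thm:xi}. Here we use that the tangent microbundle of a manifold contains an $\R^d$-bundle \cite{Kis}.

For (4), let $f\colon E\to B$ be the universal bundle with fibre $X$ over a CW model of $\BHomeo(X)$. The map to $\Baut^{\omega_X^{\An_*}}(X)$ constructed in \cite[Theorem 4.29]{LV} classifies the fibration $\sh(E)\to\sh(B)$ together with $\omega_f^{\An_*}$. By Theorem~\ref{thm:xi}(2), $\xi_f$ restricts to $\xi_X$ on each fibre. So the same fibration together with $\xi_f$ defines a map $\BHomeo(X)\to\Baut^{\xi_X}(X)$. By Theorem~\ref{thm:xi}(1), this is the required lift. For compact hypercomplete $X$, the square with $\Baut^{\omega_X^{\An_*}}(X)$ in its upper right corner commutes by \cite[Corollary 4.30]{LV}, and hence so does ours.
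\end{proof}

\subsection{A homotopy manifold which is not smooth}
Fix $d\geq3$, and let $Q=[0,1]^{\mathbb N}$ be the Hilbert cube. All its local homology groups vanish. We first replace one point of $Q$ by a disc along which the local homology is that of $\R^d$. We then do this at all points simultaneously, in the manner of Fedorchuk's resolutions \cite{Fed}.

\begin{lemma}\label{lem:blowup}
There is a compact ANR $T$ containing a $2$-disc $F$ such that $T/F$ is homeomorphic to $Q$ and $H_*(T,T\setminus\{z\};\Z)\cong\Z[d]$ for every $z\in F$.
\end{lemma}
\begin{proof}
Let $F=\{(u,v)\in\R^2\mid0\leq v\leq u\leq1\}$. Partition its boundary into three half-open edges, and its interior into the sets
\[\{(u,v)\mid2^{-n}\leq u<2^{-n+1},\ 0<v<u\},\qquad n\geq1.\]
Enumerate these pieces as $F_1,F_2,\dots$. Their closures converge to the vertex $(0,0)$, and each point of $F$ lies in only finitely many of the closures. Choose identifications
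\[(\overline F_i,F_i)\cong\bigl([0,1]\times[0,1]^{c_i},\ [0,1)\times(0,1)^{c_i}\bigr),\qquad c_i\in\{0,1\},\]
and put $k_i=d-1-c_i\geq1$.

Regard the spaces $\R^{k_i}$ as mutually orthogonal subspaces of $\ell^2$, and choose unit vectors $e_i\in\R^{k_i}$. Let $N_i$ be the image of the embedding
\[D^{k_i}\times[0,1]^{c_i}\to\overline F_i\times\ell^2,\qquad(w,t)\mapsto\bigl((|w|,t),\ 2^{-i}(w-|w|e_i)\bigr).\]
The cell $N_i$ meets $F=F\times\{0\}$ in $\overline F_i$, and different cells meet only inside $F$. Their union $N$ is compact and finite dimensional, and the first projection is a retraction $g\colon N\to F$.

Each $N_i$ strongly deformation retracts onto $\overline F_i$. The diameters of the $N_i$ tend to zero, so any collection of these deformations can be carried out simultaneously. In particular $N$ strongly deformation retracts onto $F$. Hence it is contractible, and locally contractible at the points of $F$. Every other point has a neighbourhood which is open in one of the cells. Being finite dimensional and locally contractible, $N$ is an ANR.

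Embed $N$ in a face of $Q$ and put $T=Q\cup_gF$. This is a compact ANR by the adjunction theorem for ANRs, see \cite[Chapter V]{Bor}. Chapman's complement theorem \cite{Cha} says that Z-sets of the same shape in $Q$ have homeomorphic complements. Thus $T\setminus F=Q\setminus N$ is homeomorphic to the complement of a point in $Q$. Passing to one-point compactifications gives $T/F\cong Q$.

It remains to compute the local homology at $z\in F$. Write $C_*(A\,|\,A')$ for the singular chain complex of the pair $(A,A\setminus A')$, and let $Z=g^{-1}(z)$. Closed embeddings of ANRs are cofibrations. So both $T$ and
\[T\setminus\{z\}=(Q\setminus Z)\cup_{N\setminus Z}(F\setminus\{z\})\]
are homotopy pushouts. Since $Z$ lies in a face, $Q\setminus Z$ is star-shaped, and $C_*(Q\,|\,Z)\simeq0$. Using that $g$ is a retraction, we obtain
\[C_*(T\,|\,z)\simeq\cofib\bigl(C_*(N\,|\,Z)\to C_*(F\,|\,z)\bigr)\simeq\cofib\bigl(C_*(F\,|\,z)\to C_*(N\,|\,Z)\bigr)[1].\]
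The cells $N_i$ with $z\notin\overline F_i$ miss $Z$, so deforming them into $F$ does not change $C_*(N\,|\,Z)$. Finitely many cells remain. By Mayer--Vietoris,
\[C_*(T\,|\,z)\simeq\bigoplus_{i\,:\,z\in\overline F_i}M_i[1],\qquad M_i=\cofib\bigl(C_*(\overline F_i\,|\,z)\to C_*(N_i\,|\,Z\cap N_i)\bigr).\]
Write $z=(r,t)$ in the coordinates of $\overline F_i$, and let $S_r\subseteq D^{k_i}$ be the set of vectors of norm $r$. By the K\"unneth theorem,
\[M_i\simeq\cofib\bigl(C_*([0,1]\,|\,r)\to C_*(D^{k_i}\,|\,S_r)\bigr)\otimes C_*([0,1]^{c_i}\,|\,t).\]
The first factor is $\Z[k_i]$ for $r=0$, it is $\widetilde C_*(S^{k_i-1})[1]\simeq\Z[k_i]$ for $0<r<1$, and it is zero for $r=1$. The second factor is $\Z[c_i]$ for $t\in(0,1)^{c_i}$ and zero otherwise. So $M_i\simeq\Z[d-1]$ if $z\in F_i$, and $M_i\simeq0$ if not. Since $z$ lies in exactly one $F_i$, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:example}
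For every $d\geq3$ there is a first countable compact $\An_*$-homotopy manifold $X$ of dimension $d$ with $\sh(X)\simeq*$. For every non-zero connective $\bE_\infty$-ring $R$, the sheaf $\omega_X^R$ is not locally constant. In particular, $X$ is not $R$-smooth.
\end{theorem}
\begin{proof}
The Hilbert cube is homogeneous. By Lemma~\ref{lem:blowup}, we can thus choose for every $y\in Q$ a map $\pi_y\colon T\to Q$ with $\pi_y^{-1}(y)=F$ which is a homeomorphism over $Q\setminus\{y\}$. For a finite subset $S\subseteq Q$, let $X_S$ be the fibre product over $Q$ of the maps $\pi_y$ with $y\in S$. It is locally homeomorphic to open subsets of $T$ or $Q$, and so is $\An$-locally contractible. Let $X=\lim_SX_S$, with projections $q_S\colon X\to X_S$. This is a compact Hausdorff space.

We claim that for every open $O\subseteq X_S$ the projection induces an equivalence
\begin{equation}\label{eq:shape}
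\sh(q_S^{-1}O)\simeq\sh(O).
\end{equation}
Let $A$ be an anima and $C\subseteq X_S$ a compact subset. For a finite set $S'\supseteq S$, let $r\colon C_{S'}\to C$ be the base change of $X_{S'}\to X_S$. It is a homeomorphism over the complement of a finite set, and its remaining fibres are discs. The unit $A_C\to r_*A_{C_{S'}}$ is an equivalence over that complement. By proper base change \cite[\S7.3.1]{HTT}, it is also an equivalence over the finite set. So it is an equivalence. Sections of a constant sheaf take cofiltered limits of compact Hausdorff spaces to colimits, by \cite[\S7.1]{HTT} and the classical continuity of homotopy classes of maps to CW complexes. Hence
\[\Gamma(q_S^{-1}C;A)\simeq\colim_{S'}\Gamma(C_{S'};A)\simeq\Gamma(C;A).\]
Taking the limit over all compact $C\subseteq O$ proves \eqref{eq:shape}.

The sets $q_S^{-1}O$ form a basis of $X$ which is closed under finite intersections, so they generate $\Shv(X;\An)$ under colimits. By \eqref{eq:shape} they have constant shape. The sheaves $H$ for which $\Map(H,a^*(-))$ is corepresentable are closed under colimits, so $X$ is $\An$-locally contractible. The case $S=\emptyset$ gives $\sh(X)\simeq\sh(Q)\simeq*$.

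Let $x\in X$ lie over $y\in Q$, and consider $q=q_{\{y\}}\colon X\to T$. Then $z=q(x)$ lies in $F$. Moreover $q^{-1}(z)=\{x\}$, since $\pi_{y'}^{-1}(y)$ is a point for $y'\neq y$. As $q$ is closed, the preimages of a neighbourhood basis of $z$ form a neighbourhood basis of $x$. So $X$ is first countable. By \eqref{eq:shape}, the cofibre of $\sh(X\setminus\{x\})\to\sh(X)$ agrees with that of $\sh(T\setminus\{z\})\to\sh(T)$, which has reduced homology $\Z[d]$. All stalks of $\omega_X$ are therefore $\bS[d]$, and $X$ is an $\An_*$-homotopy manifold by Proposition~\ref{prop:recallunstable}.

Suppose that $\omega_X^R$ were locally constant. Since $\sh(X)$ is contractible, it would be the constant sheaf $R_X[d]$. As $X$ is compact, Proposition~\ref{prop:recall} would give
\[R\simeq a_\sharp R_X\simeq\Gamma(X;\omega_X^R)\simeq R[d].\]
This is impossible for a non-zero connective $R$.
\end{proof}

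In particular, the hypercompleteness assumptions in the stable and unstable local orientability theorems \cite[Theorems 4.15 and 4.26]{LV} are redundant for locally metrizable spaces, but cannot be omitted in general.

\appendix
\section{Towers and their duals}\label{app}

This appendix contains the two finiteness statements used in Section 3. Statements of this kind underlie the work of Harlap and Mitchell \cite{Har,Mit}, see also \cite[\S V.16]{Bre97}. We give proofs of the versions that we need.

\begin{lemma}\label{lem:towerfield}
Let $C_0\leftarrow C_1\leftarrow\cdots$ be a tower of vector spaces over a field $K$ such that $\colim_nC_n^\vee$ has at most countable dimension. Then for every $m$ there is an $n\geq m$ such that $C_n\to C_m$ has finite rank.
\end{lemma}
\begin{proof}
We may take $m=0$. If the claim fails, we can choose linearly independent vectors $v_0,v_1,\dots$ in $C_0$ such that $v_n$ lies in the image of $C_n$. Evaluation on these vectors is a surjection $C_0^\vee\to\prod_{\mathbb N}K$. A functional which vanishes in $\colim_nC_n^\vee$ kills all but finitely many $v_n$. So the image of $C_0^\vee$ in the colimit surjects onto $\prod_{\mathbb N}K/\bigoplus_{\mathbb N}K$. The latter has uncountable dimension, a contradiction.
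\end{proof}

\begin{lemma}\label{lem:towerPID}
Let $R$ be a countable PID, and let $C_0\leftarrow C_1\leftarrow\cdots$ be a tower in $\Mod_R$ whose terms have countable homotopy groups. If $\colim_n\pi_k(C_n^\vee)$ is countable, then $\pi_k(C_0^\vee)\to\pi_k(C_n^\vee)$ has finitely generated image for some $n$.
\end{lemma}
\begin{proof}
Represent the tower by chain maps between complexes of countably generated free modules. The terms of the dual complexes are countable products of copies of the discrete ring $R$. They are Polish groups, and all differentials and transition maps are continuous.

Let $Z$ be the Polish group of $k$-cycles in $C_0^\vee$, and let $Z_n\subseteq Z$ be the submodule of cycles which become boundaries in $C_n^\vee$. Each $Z_n$ is analytic, and so has the Baire property \cite[21.6]{Kec}. By assumption $\bigcup_nZ_n$ has countable index in $Z$, so some $Z_n$ is not meagre. By Pettis's theorem \cite[9.9]{Kec}, a non-meagre subgroup with the Baire property is open. Thus $Z_n$ contains the kernel of a projection $Z\to R^l$ onto finitely many coordinates. The image in question is $Z/Z_n$. It is a subquotient of $R^l$, and hence finitely generated.
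\end{proof}

\end{document}
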